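\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\proj}{pr}
\DeclareMathOperator{\Link}{Link}
\newcommand{\TA}{\mathcal A}
\newcommand{\TN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\II}{\mathcal I}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{nothm}{Informal Claim}

\title{A short proof of the CSP Dichotomy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Bulatov and Zhuk that the Constraint
Satisfaction Problem over a finite language is tractable if the language has a
weak near-unanimity polymorphism, and NP-complete otherwise. Our algorithm
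eliminates one subdirectly irreducible domain at a time. It solves the instance
recursively modulo the monolith and then applies either consistency checking or
Gaussian elimination. The proof of tractability quotes only two results: the
Absorption Theorem, and the theorem that finite abelian Taylor algebras are affine.
\end{abstract}

\section{Introduction}

Fix a finite set $A$ and a \emph{constraint language} $\Gamma$, that is, a set of
relations on $A$. An input of the Constraint Satisfaction Problem $\CSP(\Gamma)$
is a conjunction of formulas $R(x_1,\dots,x_m)$ with $R\in\Gamma$. The question is
whether some assignment of elements of $A$ to the variables makes it true. Feder
and Vardi \cite{FV} conjectured that no such problem has intermediate complexity.
Bulatov \cite{Bul17} and Zhuk \cite{Zhuk20} confirmed this independently in 2017.
The border between the easy and the hard cases is described by two notions.

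An operation $f\colon A^n\to A$ is a \emph{polymorphism} of $\Gamma$ if applying
it coordinatewise to tuples of a relation $R\in\Gamma$ always gives a tuple of $R$.
It is a \emph{weak near-unanimity operation (WNU)} if $n\ge2$ and the value
$f(x,\dots,x,y,x,\dots,x)$ does not depend on the position of $y$.

\begin{thm}[\cite{Bul17,Zhuk20}]\label{main}
Let $\Gamma$ be a finite constraint language on a finite set. If $\Gamma$ has a
WNU polymorphism, then $\CSP(\Gamma)$ is in P. Otherwise it is NP-complete.
\end{thm}

The hardness half is older \cite{BJK,MM}, and we quote it, as the earlier proofs
do. The difficulty lies in the other half. Bulatov's proof, also in its simplified
form \cite{Bul20}, rests on his theory of coloured graphs of algebras and on
separation of congruence intervals. Zhuk's simplified proof \cite{Zhuk24} develops
six types of subuniverses, together with irreducible congruences and bridges, and
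then runs an induction over crucial instances and their expanded coverings.

We choose a different algorithm, one that is easier to analyse. Recursion gives us
access to a single relation of large arity, the set of \emph{relaxed solutions},
and the algebra is applied to this relation instead of the instance. It is then
enough to have two types of subuniverses and one theorem about subdirect relations
(Theorem~\ref{key}). Apart from basic universal algebra, we assume only
Theorems~\ref{absorption} and~\ref{affine}, both of which predate the dichotomy.

The running time is a polynomial whose degree depends on $\Gamma$. We do not
reprove the correctness of Zhuk's own algorithm, and we do not treat the second
result of \cite{Zhuk24}, on XY-symmetric operations.

\subsection{The algorithm}

We regard the domains of the variables as algebras and use induction on the number
of their isomorphism types. Let $A$ be a largest domain. We may assume that $A$
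has a least nonzero congruence $\mu$. Let $\zeta$ be the centralizer of $\mu$.

A relaxed solution chooses a tuple from each constraint. Two chosen tuples must
agree on common variables, except that on variables with domain $A$ they need only
agree modulo $\mu$. The relaxed solution is \emph{exact} on a variable if they do
agree there. Relaxed solutions can be found by recursion, and it remains to make
one of them exact everywhere. There are three cases, stated precisely in
Section~\ref{mainstatements}.

\begin{nothm}
Let $\zeta$ be the equality relation. If exactness can be achieved, in a
consistent way, on every small set of variables, then there is a solution.
\end{nothm}

\begin{nothm}
Let $\mu\subseteq\zeta\ne A^2$. Group into \emph{strands} the variables whose
values modulo $\zeta$ determine each other. If exactness can also be achieved on
each strand separately, then there is a solution.
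\end{nothm}

\begin{nothm}
Let $\zeta=A^2$. Then the errors of the relaxed solutions form an affine space
over $\mathbb Z_p$, and this space can be computed by recursion.
\end{nothm}

A strand may be large. However, fixing the $\zeta$-block of one of its variables
shrinks the domains of all of them, so recursion applies to it too. The whole
algorithm is as follows.

\medskip
\begin{algorithmic}[1]
\Function{Solve}{$\II$}
\If{all domains have one element} \Return whether all constraints are nonempty
\EndIf
\State $A:=$ a largest domain of $\II$
\If{$A$ is not subdirectly irreducible}
  \State split each variable with domain $A$ in two; \Return \Call{Solve}{$\II$}
\EndIf
\If{$\zeta=A^2$} \Return whether $0$ lies in the space of errors
  \Comment{Theorem~\ref{central}}
\EndIf
\State make $\II$ consistent, returning ``No'' on failure
  \Comment{Lemma~\ref{prune}}
\If{no variable has domain $A$} \Return \Call{Solve}{$\II$}
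\EndIf
\State \Return ``Yes'' \Comment{Theorems~\ref{nonabelian} and~\ref{abelian}}
\EndFunction
\end{algorithmic}

\subsection{History and sources of the ideas}

Most ingredients have predecessors. Factoring by monoliths and splitting a group
of variables along centralizer blocks are taken from Bulatov's block-minimality
\cite{Bul17}. Strands, and induction on a set of isomorphism types, go back to
notes of Markovi\'c, McKenzie and Mar\'oti, now published in \cite{SMB}.

The closest work on the algebraic side is \cite{Zhuk24}. Our stable subuniverses
are a variant of its chains of strong subuniverses, and of Brady's stable
subalgebras \cite[Section 3.15]{Brady}, from which we take the name and the list
of closure properties. Lemma~\ref{squaring} adapts a repeated squaring argument of
\cite{Zhuk24}. Lemma~\ref{notlinked} plays the role of the intersection theorem
and the parallelogram property there. The first half of Lemma~\ref{full} is a
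standard consequence of the Absorption Theorem \cite{BK}.

The end of the proof of Theorem~\ref{key} follows the analysis of critical
relations by Kearnes and Szendrei \cite{KS}. The difference algebra of
Lemma~\ref{difference} is due to Freese \cite{Freese} for modular varieties and to
Willard \cite{Willard} in a generality that covers ours. The pairs recorded in
Theorem~\ref{central} are the compact representations of Bulatov and Dalmau
\cite{BD}. We prove everything that we take from these sources.

What we add is the reduction to the relation of relaxed solutions, a definition of
stability that needs only ordinary absorption, and the observation that compact
representations determine affine images even without a Mal'tsev operation.

\subsection{Structure of the paper}

Section~\ref{stable} defines stable subuniverses and states three algebraic
results. Section~\ref{dichotomy} derives Theorem~\ref{main} from them.
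Section~\ref{proofs}, which does not depend on Section~\ref{dichotomy}, proves them.

\section{Stable subuniverses}\label{stable}

\subsection{Auxiliary definitions}

\textbf{Algebras.}
Fix $n\ge2$. An \emph{algebra} is a finite nonempty set with one basic operation
$w$, which is an $n$-ary WNU and is idempotent: $w(x,\dots,x)=x$. We use the same
letter for an algebra and its universe, and write $B\le A$ if $B$ is a nonempty
subuniverse of $A$. Singletons and blocks of congruences are subuniverses. The
equality relation is denoted by $0_A$ or $0$. An algebra is \emph{simple} if it has
exactly two congruences. It is \emph{subdirectly irreducible} if it has a least
nonzero congruence, called the \emph{monolith}.

\textbf{Relations.}
We write $R\le_{sd}A_1\times\dots\times A_m$ if $R$ is a subalgebra of the product
that projects onto every factor. The projection to a set $K$ of coordinates is
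denoted by $\proj_K$. Binary relations are composed from left to right, and
$C\circ S=\{b\mid (c,b)\in S\text{ for some }c\in C\}$.

Let $S\le_{sd}A\times B$. A \emph{fork} of $S$ consists of pairs
$(a,b),(a',b)\in S$ with $a\ne a'$. An element $b\in B$ is \emph{full} for $S$ if
$A\times\{b\}\subseteq S$. The powers of $S\circ S^{-1}$ increase to a congruence
of $A$, denoted by $\Link(S)$, and $S$ is \emph{linked} if $\Link(S)=A^2$.

\textbf{Absorption.}
We say that $C\le B$ \emph{absorbs} $B$ with a term $f$ if $f(b_1,\dots,b_k)\in C$
whenever all $b_i$ lie in $B$ and at most one lies outside $C$. An algebra is
\emph{absorption-free} if no proper subalgebra absorbs it. Absorption passes to
images and preimages under surjective homomorphisms.

Consider the term $f(g(\dots),\dots,g(\dots))$ with all variables distinct. It
witnesses every absorption witnessed by $f$ or by $g$, and it shows that
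absorption is transitive. So for every algebra $B$ we can fix one term, of some
arity $k(B)\ge2$, that witnesses all absorptions between subalgebras of $B$.

\textbf{Centralizers.}
The \emph{centralizer} $(0:\beta)$ of a congruence $\beta$ is the set of pairs
$(a,b)$ such that
\[
f(a,\bar u)=f(a,\bar v)\iff f(b,\bar u)=f(b,\bar v)
\]
for every term $f$ and all coordinatewise $\beta$-related tuples $\bar u,\bar v$.
It is a congruence, and it shrinks when $\beta$ grows. We call $\beta$
\emph{abelian} if $\beta\subseteq(0:\beta)$. An algebra $A$ is abelian if the
congruence $A^2$ is.

\textbf{Quoted results.}
The following two theorems hold for all finite idempotent algebras in a variety
with a Taylor term, and so for ours.

\begin{thm}[Absorption Theorem \cite{BK}]\label{absorption}
If $A$ and $B$ are absorption-free and $S\le_{sd}A\times B$ is linked, then
$S=A\times B$.
\end{thm}

\begin{thm}[\cite{HM}; see \cite{BKS} for a short proof]\label{affine}
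Every abelian algebra $A$ is affine. That is, there is an abelian group $(A;+)$
such that $x-y+z$ is a term operation of $A$ and
$w(x_1,\dots,x_n)=r_1(x_1)+\dots+r_n(x_n)$ for some group endomorphisms $r_i$.
\end{thm}

\subsection{Definition of stable subuniverses}

Let $C\le B$, where $C=B$ is allowed. We call $C$ a \emph{step} in $B$
\begin{itemize}
\item \emph{of type $\TA$} if $C$ absorbs $B$;
\item \emph{of type $\TN$} if $C$ is a neighbourhood $\{q\}\circ S$, where $Q$ is
a simple absorption-free algebra, $S\le_{sd}Q\times B$, and $q\in Q$.
\end{itemize}
We call $C$ \emph{stable in $B$} if there is a chain
$B=B_0\supseteq B_1\supseteq\dots\supseteq B_m=C$ in which every $B_{i+1}$ is a
step in $B_i$. An element $b$ is stable if $\{b\}$ is.

\subsection{Properties of stable subuniverses}

\begin{lem}\label{closure}
Stable subuniverses have the following properties.
\begin{enumerate}
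\item[(e)] Every stable subuniverse of $B$ contains a stable element of $B$.
\item[(h)] Under a surjective homomorphism, images and preimages of steps are
steps of the same type, and those of stable subuniverses are stable.
\item[(i)] If $K$ and $L$ are stable in $B$ and intersect, then $K\cap L$ is
stable in $K$, and hence in $B$.
\item[(r)] Let $R\le_{sd}A_1\times\dots\times A_m$ and let $B_j$ be stable in
$A_j$ for all $j$. If $R\cap(B_1\times\dots\times B_m)$ is nonempty, then it is
stable in $R$ and its $j$-th projection is stable in $A_j$.
\end{enumerate}
\end{lem}

The next theorem is the core of the proof. It describes how a tuple of stable
elements can lie outside a relation although it belongs to it both locally and
modulo the monolith.

\begin{thm}\label{key}
Let $B$ be subdirectly irreducible with monolith $\nu$, let $R\le_{sd}B^J$, and
let $a\in B^J\setminus R$. Suppose
\begin{enumerate}
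\item $a_y$ is stable in $B$ for every $y\in J$;
\item $\proj_K(a)\in\proj_K(R)$ for every $K\subseteq J$ with $|K|\le k(B)$;
\item some tuple of $R$ is coordinatewise $\nu$-related to $a$.
\end{enumerate}
Then $\nu$ is abelian. Moreover, there are $J'\subseteq J$ and $x\in J'$ such that
$\proj_{J'}(a)\notin\proj_{J'}(R)$ and, for all $y\in J'$ and $r,r'\in R$,
\[
(r_y,r'_y)\in\nu\ \Longrightarrow\ (r_x,r'_x)\in(0:\nu).
\]
\end{thm}

In the last statement $\mu$ is viewed as a subalgebra of $A^2$, and $\delta(a,b)$
should be thought of as $b-a$.

\begin{lem}\label{difference}
Let $A$ be subdirectly irreducible with abelian monolith $\mu$, and put
$\zeta=(0:\mu)$. Then $0_A$ and $\mu$ are the only reflexive subalgebras of $\mu$.
Moreover, there are a subdirectly irreducible algebra $D$, whose monolith $\nu$
satisfies $(0:\nu)=\nu$, and a surjective homomorphism $\delta\colon\mu\to D$ such
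that
\begin{enumerate}
\item[(a)] $\delta(a,b)$ and $\delta(a',b')$ are $\nu$-related if and only if
$(a,a')\in\zeta$;
\item[(b)] $\delta(a,a)=\delta(a',b')$ if and only if $(a,a')\in\zeta$ and $a'=b'$.
\end{enumerate}
\end{lem}

\section{Proof of the CSP Dichotomy Conjecture}\label{dichotomy}

\subsection{Additional definitions}

\textbf{Instances.}
A finite set $\KK$ of pairwise nonisomorphic algebras is \emph{closed} if it
contains, up to isomorphism, all subalgebras and quotients of its members. We
identify isomorphic domains. In an instance $\II$ of $\CSP(\KK)$ every variable
has a domain from $\KK$. Every constraint $C$ consists of a set of variables, its
\emph{scope}, and a possibly empty subuniverse $R_C$ of the product of their
domains, given as a list of tuples. Every variable lies in some scope.

\textbf{The inductive setting.}
Until the end of Section~\ref{mainstatements} we assume the following.
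\begin{itemize}
\item $\KK$ is closed and $A$ is a member of $\KK$ of maximal size.
\item $A$ is subdirectly irreducible with monolith $\mu$, and $\zeta=(0:\mu)$.
\item $\CSP(\KK')$ is in P, where $\KK'=\KK\setminus\{A\}$.
\end{itemize}
The set $\KK'$ is closed and contains all proper subalgebras and proper quotients
of $A$. Solutions of instances of $\CSP(\KK')$ can also be \emph{found} in
polynomial time, by fixing the variables one at a time. Either $\zeta=0$, or
$\mu\subseteq\zeta$ and $\mu$ is abelian. In the latter case $D$, $\nu$ and
$\delta$ are those of Lemma~\ref{difference}.

\textbf{Relaxed solutions.}
Let $\II$ be an instance of $\CSP(\KK)$ and let $X$ be the set of its variables
with domain $A$. An \emph{occurrence} of a variable $x$ is a pair $o=(C,x)$ with
$x$ in the scope of $C$. For $t=(t_C)_C\in\prod_C R_C$ we write $t(o)=t_C(x)$. We
call $t$ a \emph{relaxed solution} if its values at any two occurrences of a
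variable $x$ are $\mu$-related when $x\in X$, and equal when $x\notin X$. The
relaxed solutions form a subuniverse $T$ of $\prod_C R_C$.

We call $t\in T$ \emph{exact on} $U\subseteq X$ if, for each $x\in U$, it has the
same value $t(x)$ at all occurrences of $x$. The elements of $T$ that are exact on
$U$ form a subuniverse. Those exact on $X$ are the solutions of $\II$.

Let $\II/\mu$ be the instance of $\CSP(\KK')$ obtained by replacing the domain of
every $x\in X$ by $A/\mu$, and every relation by its image. To choose a relaxed
solution is to choose a solution of $\II/\mu$ and then lift it to each $R_C$
independently.

\textbf{Strands.}
Suppose $\mu\subseteq\zeta$. For $x\in X$ let $q_x\colon T\to A/\zeta$ send $t$ to
the $\zeta$-block containing its values at the occurrences of $x$. Two variables
$x,y\in X$ lie in the same \emph{strand} if $q_x$ and $q_y$ have the same kernel.

\textbf{Consistency.}
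Suppose $\zeta\ne A^2$. Put $k=k(A)$ if $\zeta=0$, and $k=k(D)$ otherwise. We call
$\II$ \emph{consistent} if $X\ne\varnothing$ and the following conditions hold.
\begin{enumerate}
\item[(c1)] For every nonempty $K\subseteq X$ with $|K|\le k|A|$ there is a
designated constraint with scope $K$, whose relation we denote by $R_K$. Also
$R_{\{x\}}=A$ for all $x\in X$.
\item[(c2)] For each such $K$ and each $r\in R_K$, some $t\in T$ is exact on $K$
and satisfies $t(x)=r(x)$ for all $x\in K$.
\item[(c3)] If $\zeta\ne0$, then for all $x\in X$ and $b\in A$, some $t\in T$ is
exact on the strand of $x$ and satisfies $t(x)=b$.
\end{enumerate}
By (c1) and (c2), $T$ is nonempty, and $t\mapsto t(o)$ maps $T$ onto $A$ for every
occurrence $o$ of a variable from $X$. In particular, every $R_K$ is subdirect.

\subsection{Auxiliary statements}

\begin{lem}\label{oracle}
Given $U\subseteq X$ and proper subalgebras $B_x$ of $A$ for $x\in U$, we can
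decide in polynomial time whether some $t\in T$ is exact on $U$ and has
$t(x)\in B_x$ for all $x\in U$.
\end{lem}

\begin{proof}
Restrict each $x\in U$ to the domain $B_x$, and factor the other variables of $X$
by $\mu$. The result is an instance of $\CSP(\KK')$, and it has a solution exactly
when such $t$ exists.
\end{proof}

\begin{lem}\label{prune}
Suppose $\zeta\ne A^2$. In polynomial time we can either find that $\II$ has no
solution, or transform it into an equivalent instance that is consistent or has
$X=\varnothing$.
\end{lem}

\begin{proof}
Add the polynomially many constraints $R_K=A^K$ required by (c1). Then repeatedly
apply the first applicable rule below.
\begin{enumerate}
\item If some $R_{\{x\}}$ with $x\in X$ is empty, reject. If it is a proper
subalgebra of $A$, make it the domain of $x$ and restrict all constraints
accordingly. Then $x$ leaves $X$.
\item If (c2) fails for some $K$, delete from $R_K$ all tuples for which it fails.
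\item If (c3) fails for some $x$, delete from $R_{\{x\}}$ all $b$ for which it fails.
\end{enumerate}
The tuples that survive rule 2 or 3 form a projection of the set of relaxed
solutions exact on $K$, or on the strand of $x$. So they form a subuniverse, and
no solution is lost. Every round deletes a tuple or shrinks $X$, so there are
polynomially many rounds.

Condition (c2) is tested by Lemma~\ref{oracle} with singletons $B_x$. When we test
(c3), conditions (c1) and (c2) hold. Hence, for distinct $x,y\in X$, the image of
$(q_x,q_y)$ is $R_{\{x,y\}}$ taken modulo $\zeta$. So $x$ and $y$ lie in one strand
exactly when this relation is a bijection. The requirement $t(x)=b$ thus confines
every other variable of the strand to a known $\zeta$-block. These blocks are
proper subalgebras because $\zeta\ne A^2$, and Lemma~\ref{oracle} applies again.
\end{proof}

\subsection{Main statements}\label{mainstatements}

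\begin{thm}\label{nonabelian}
If $\zeta=0$, then every consistent instance has a solution.
\end{thm}

\begin{proof}
Call an assignment $a\colon U\to A$, where $U\subseteq X$, \emph{good} if its values
are stable in $A$ and some $t\in T$ is exact on $U$ and agrees with $a$. The empty
assignment is good. It suffices to extend a good assignment $a$ to any
$z\in X\setminus U$.

By Lemma~\ref{closure}, the relaxed solutions witnessing that $a$ is good form a
stable subuniverse of $T$. So one of them, $t$, is stable in $T$. Its values at
the occurrences of $z$ lie in one $\mu$-block $E$, which is stable in $A$ by
Lemma~\ref{closure}(h). For $K\subseteq U$ with $|K|<k$, put
\[
E_K=\{b\in E\mid (a|_K,b)\in R_{K\cup\{z\}}\}.
\]

We claim that any family of at most $|A|$ of these sets has a common element. Let
$L$ be the union of their index sets, so that $|L\cup\{z\}|\le k|A|$. The component
of $t$ in $R_{L\cup\{z\}}$ has the form $(a|_L,b)$ with $b\in E$. By (c2), some
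relaxed solution is exact on $L\cup\{z\}$ and takes these values. Its components
show that $b$ lies in every set of the family.

It follows that all the sets $E_K$ have a common element. Otherwise we could pick
for each $b\in A$ a set omitting $b$, contrary to the claim. By
Lemma~\ref{closure}, each $E_K$ is stable in $A$, and so their intersection
contains a stable element. Let $a(z)$ be such an element.

Let $J$ be the set of occurrences of the variables from $U\cup\{z\}$, and let
$R\le_{sd}A^J$ be the projection of $T$ to $J$. Let $\bar a\in A^J$ give the value
$a(x)$ to every occurrence of $x$. We check conditions 1--3 of Theorem~\ref{key}
for $\bar a$. Condition 1 is clear, and $t$ witnesses condition 3. It also
witnesses condition 2 for sets of occurrences not involving $z$. Any other set of
at most $k$ occurrences involves $z$ and a set $K\subseteq U$ with $|K|<k$. For it
we apply (c2) to $(a|_K,a(z))\in R_{K\cup\{z\}}$.

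Since $\mu$ is not abelian, Theorem~\ref{key} forces $\bar a\in R$. So the extended
assignment is good.
\end{proof}

\begin{thm}\label{abelian}
If $\mu\subseteq\zeta\ne A^2$, then every consistent instance has a solution.
\end{thm}

\begin{proof}
Let $J$ be the set of pairs $e=(o,o')$ of occurrences of one variable $x_e\in X$
such that $t(o)\ne t(o')$ for some $t\in T$. Define the \emph{error}
$\delta_e(t)=\delta(t(o),t(o'))$. The projection of $T$ to $(o,o')$ is a reflexive
subalgebra of $\mu$ other than $0_A$, so it equals $\mu$ by Lemma~\ref{difference}.
Therefore
\[
R=\{(\delta_e(t))_{e\in J}\mid t\in T\}\le_{sd}D^J.
\]
Choose a stable element $t^*$ of $T$. For $e=(o,o')\in J$ put
$a_e=\delta(t^*(o),t^*(o))$. By Lemma~\ref{difference}(b), for every $t\in T$,
\begin{equation}\label{zero}
\delta_e(t)=a_e\iff t(o)=t(o')\ \text{ and }\ q_{x_e}(t)=q_{x_e}(t^*).
\end{equation}
So it suffices to prove that $a=(a_e)_{e\in J}$ lies in $R$. Assume that it does not.

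We check the conditions of Theorem~\ref{key}. By Lemma~\ref{closure}, the element
$b=t^*(o)$ is stable in $A$, hence $(b,b)$ is stable in $\mu\le_{sd}A^2$, and hence
$a_e$ is stable in $D$. For condition 2, take at most $k$ elements of $J$ and let
$K$ be the set of their variables. Applying (c2) to the component of $t^*$ in
$R_K$, we get $t\in T$ that is exact on $K$ and has $q_x(t)=q_x(t^*)$ for $x\in K$.
Now use \eqref{zero}. Condition 3 is witnessed by $t^*$, by
Lemma~\ref{difference}(a).

Since $(0:\nu)=\nu$, the theorem gives $J'\subseteq J$ and $e\in J'$ such that
$\proj_{J'}(a)\notin\proj_{J'}(R)$ and, for every $f\in J'$, the $\nu$-block of
$\delta_f(t)$ determines the $\nu$-block of $\delta_e(t)$. By
Lemma~\ref{difference}(a) this means $\ker q_{x_f}\subseteq\ker q_{x_e}$. Both
kernels have $|A/\zeta|$ blocks, so they are equal. Thus all $x_f$ with $f\in J'$
lie in the strand of $x_e$.

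By (c3), some $t\in T$ is exact on this strand and has $q_{x_e}(t)=q_{x_e}(t^*)$.
Then $q_y(t)=q_y(t^*)$ for all $y$ in the strand. By \eqref{zero} we get
$\delta_f(t)=a_f$ for all $f\in J'$, a contradiction.
\end{proof}

\begin{thm}\label{central}
If $\zeta=A^2$, then $\CSP(\KK)$ is in P.
\end{thm}

\begin{proof}
By Lemma~\ref{difference}, $\nu=D^2$, so $D$ is simple and abelian. Write $w$ on
$D$ as in Theorem~\ref{affine}. The WNU identities give $r_1=\dots=r_n$, and
idempotence gives $nr_1=\mathrm{id}$. So $r_1$ is multiplication by an integer, and
every subgroup defines a congruence. Hence $D=\mathbb Z_p$ for a prime $p$, and
$w=n^{-1}(x_1+\dots+x_n)$. Since $x-y+z$ is a term operation, the subalgebras of
powers of $D$ are affine subspaces. By Lemma~\ref{difference}(b), after a
translation we may assume that $\delta(a,b)=0$ exactly when $a=b$.

Let $J$ be the set of all pairs $(o,o')$ of occurrences of the same variable from
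$X$. Define a homomorphism $h\colon T\to\mathbb Z_p^J$ by
$h(t)=(\delta(t(o),t(o')))_{(o,o')\in J}$. The instance has a solution if and only
if $0\in h(T)$. We compute $h(T)$.

Find some $t^0\in T$, and reject if there is none. List the constraints as
$C_1,\dots,C_m$. For every $i$ and all $r,r'\in R_{C_i}$, look for $t,t'\in T$ with
\[
t_{C_j}=t'_{C_j}\ \text{ for } j<i,\qquad t_{C_i}=r,\qquad t'_{C_i}=r',
\]
and record one such pair if there is any. Such a pair exists exactly when
$\II/\mu$ has two solutions that agree on the scopes of $C_1,\dots,C_{i-1}$ and
restrict to the images of $r$ and $r'$ on the scope of $C_i$. This is an instance
of $\CSP(\KK')$, made of two copies of $\II/\mu$ with some variables identified
and some fixed. So the search takes polynomial time.

Let $N$ be the linear span of the vectors $h(t)-h(t')$ over all recorded pairs. We
claim that $h(T)=h(t^0)+N$, after which Gaussian elimination decides whether
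$0\in h(T)$. The inclusion $\supseteq$ holds because $h(T)$ is an affine subspace.

For the other inclusion, let $g\colon T\to\mathbb Z_p^J/N$ be $h$ followed by the
quotient map. We show by downward induction on $i$ that $g(t)$ depends only on the
first $i$ components of $t$. This is trivial for $i=m$, and for $i=0$ it is what we
need. Suppose it holds for some $i\ge1$. Then $g$ is a homomorphism on the
projection of $T$ to the first $i$ components. Write the elements of this
projection as $(u,r)$ with $r\in R_{C_i}$.

Let $(u,r)$ and $(u,r')$ be two such elements. The pair recorded for $i,r,r'$
gives elements $(u',r)$ and $(u',r')$ with $g(u',r)=g(u',r')$. Since $w$ is a WNU,
\[
w\big((u,r),\dots,(u,r),(u,r),(u',r')\big)=
w\big((u,r),\dots,(u,r),(u,r'),(u',r)\big).
\]
Applying $g$ and cancelling, we get $g(u,r)+g(u',r')=g(u,r')+g(u',r)$. Hence
$g(u,r)=g(u,r')$, which is the statement for $i-1$.
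\end{proof}

\subsection{Proof of the main result}

\begin{thm}\label{tractable}
$\CSP(\KK)$ is in P for every closed set $\KK$.
\end{thm}

\begin{proof}
We use induction on $|\KK|$. If all members of $\KK$ have one element, it suffices
to check that no constraint is empty. Otherwise let $A\in\KK$ have maximal size.
Then $\KK'=\KK\setminus\{A\}$ is closed, so $\CSP(\KK')$ is in P.

If $A$ is not subdirectly irreducible, it has nonzero congruences $\alpha,\beta$
with $\alpha\cap\beta=0$, and so it embeds into $A/\alpha\times A/\beta$. Replace
each variable with domain $A$ by two variables with domains $A/\alpha$ and
$A/\beta$, and each relation by its image. This gives an equivalent instance of
$\CSP(\KK')$.

Suppose $A$ is subdirectly irreducible. If $\zeta=A^2$, apply
Theorem~\ref{central}. Otherwise apply Lemma~\ref{prune}. Unless it rejects, it
returns either an instance of $\CSP(\KK')$, which we solve, or a consistent
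instance, which has a solution by Theorem~\ref{nonabelian} or~\ref{abelian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a unary polymorphism $e$ of $\Gamma$ with minimal image $A_0$. Passing to a
power, we may assume $e\circ e=e$. Let $\Gamma_0$ be the restriction of $\Gamma$ to
$A_0$. Then $\CSP(\Gamma)$ and $\CSP(\Gamma_0)$ have the same satisfiable
instances. Also $\Gamma_0$ is a \emph{core}: all its unary polymorphisms are
permutations.

Suppose $f$ is a WNU polymorphism of $\Gamma$. The restriction $f_0$ of $e\circ f$
to $A_0$ is a WNU polymorphism of $\Gamma_0$. The map $g(x)=f_0(x,\dots,x)$ is a
permutation, and $g^{-1}$ is a power of $g$. So $w=g^{-1}\circ f_0$ is an
idempotent WNU polymorphism of $\Gamma_0$. View each constraint as a relation on
its distinct variables. Then $\CSP(\Gamma_0)$ is a special case of $\CSP(\KK)$,
where $\KK$ consists of the quotients of subalgebras of $(A_0;w)$, and
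Theorem~\ref{tractable} applies.

If $\Gamma$ has no WNU polymorphism, then neither has $\Gamma_0$, since a WNU
polymorphism $f_0$ of $\Gamma_0$ would give $f_0(e(x_1),\dots,e(x_n))$. The CSP of
a core without a WNU polymorphism is NP-complete by \cite{BJK,MM}.
\end{proof}

\section{Proof of the properties of stable subuniverses}\label{proofs}

Throughout this section $Q$ and $Q'$ denote simple absorption-free algebras.

\subsection{Intersection property}

\begin{lem}\label{meets}
A step of type $\TN$ in $B$ meets every absorbing subuniverse of $B$.
\end{lem}

\begin{proof}
Let $S\le_{sd}Q\times B$ and let $B_0$ absorb $B$. Then $B_0\circ S^{-1}$ absorbs
$Q$, so it equals $Q$. Hence $B_0$ meets every $\{q\}\circ S$.
\end{proof}

\begin{lem}\label{full}
Suppose $S\le_{sd}Q\times P$ has a fork. Then every minimal absorbing subuniverse
of $P$ consists of full elements, and every stable subuniverse of $P$ contains a
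full element.
\end{lem}

\begin{proof}
Since $Q$ is simple, $S$ is linked, say $(S\circ S^{-1})^m=Q^2$. Let $P_0$ be a
minimal absorbing subuniverse of $P$. It is absorption-free, by transitivity of
absorption. The relation $S_0=S\cap(Q\times P_0)$ absorbs $S$, and it is subdirect
in $Q\times P_0$ by Lemma~\ref{meets}.

Applying the absorbing term to paths of length $2m$ shows that
$\tau=(S_0\circ S_0^{-1})^m$ absorbs $Q^2$. So for every $q\in Q$ the nonempty set
$\{q\}\circ\tau$ absorbs $Q$, and hence equals $Q$. Thus $S_0$ is linked, and
$S_0=Q\times P_0$ by Theorem~\ref{absorption}.

Now let $C$ be a step in $P$. If it has type $\TA$, it contains a minimal absorbing
subuniverse of $P$. If it has type $\TN$, it meets one by Lemma~\ref{meets}. In
both cases $C$ contains a full element. So $S\cap(Q\times C)$ is subdirect in
$Q\times C$ and has a fork, and we can repeat the argument along a chain of steps.
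\end{proof}

\begin{proof}[Proof of Lemma~\ref{closure}(e),(h)]
For (e) it suffices to find a proper step in any algebra $B$ with $|B|>1$. If $B$
has a proper absorbing subuniverse, we take it. Otherwise let $\theta$ be a maximal
proper congruence. Then $B/\theta$ is simple and absorption-free, and each block
of $\theta$ is a step of type $\TN$.

Claim (h) is clear for steps of type $\TA$. For type $\TN$, take the image or the
preimage of $S$ in its second coordinate. For stable subuniverses, apply this to
every step of a chain.
\end{proof}

\begin{lem}\label{restrict}
Let $C$ be a step in $B$, let $L$ be stable in $B$, and let
$C\cap L\ne\varnothing$. Then $C\cap L$ is a step of the same type in $L$.
\end{lem}

\begin{proof}
This is clear for type $\TA$. Let $C=\{q\}\circ S$ with $S\le_{sd}Q\times B$.

We first show that a proper stable subuniverse of $Q$ is a singleton. A proper step
in $Q$ has type $\TN$, so it is given by some $S'\le_{sd}Q'\times Q$. If $S'$ had a
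fork, it would equal $Q'\times Q$ by Lemma~\ref{full}, and the step would not be
proper. So $S'$ is the graph of a homomorphism from $Q$ onto $Q'$. This
homomorphism is injective because $Q$ is simple, so the step is a singleton.

The set $L\circ S^{-1}$ contains $q$, and it is stable in $Q$ by
Lemma~\ref{closure}(h) applied to the two projections of $S$. If it is $Q$, then
$S\cap(Q\times L)$ witnesses the claim. If it is $\{q\}$, then $C\cap L=L$, and
$Q\times L$ witnesses the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{closure}(i),(r)]
Take chains of steps $(K_i)$ from $B$ to $K$ and $(L_j)$ from $B$ to $L$. We show by
induction on $i+j$ that $K_{i+1}\cap L_j$ and $K_i\cap L_{j+1}$, when defined, are
steps in $K_i\cap L_j$. By the induction hypothesis,
$K_i\cap L_0,\dots,K_i\cap L_j$ is a chain of steps. So $K_i\cap L_j$ is stable in
$K_i$, and Lemma~\ref{restrict} gives the first claim. The second is symmetric. In
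particular, the sets $K\cap L_j$ form a chain of steps from $K$ to $K\cap L$.

Claim (r) follows from (h) and (i), applied to the projections of $R$.
\end{proof}

\subsection{Abelian congruences}

\begin{lem}\label{commutator}
Let $\beta$ be a congruence of $R$ and let $g\colon R\to B$ be a surjective
homomorphism.
\begin{enumerate}
\item[(a)] If $\eta$ is a congruence with $\eta\cap\beta=0$, then
$\eta\subseteq(0:\beta)$.
\item[(b)] If $\beta$ is abelian, then some term $d$ satisfies
$d(u,u,v)=v=d(v,u,u)$ for all $(u,v)\in\beta$. Moreover, $g(\tau)$ is a congruence
for every reflexive $\tau\le\beta$.
\item[(c)] If $\ker g\cap\beta=0$ and $g(\beta)$ is a congruence, then $(0:\beta)$
is the preimage of $(0:g(\beta))$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $(a,b)\in\eta$ and $f(a,\bar u)=f(a,\bar v)$, where $\bar u$ and $\bar v$
are $\beta$-related. Then $f(b,\bar u)$ and $f(b,\bar v)$ are related by both
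$\eta$ and $\beta$, so they are equal.

(b) The blocks of $\beta$ are abelian algebras, and so is their product. Let $d$ be
the term $x-y+z$ that Theorem~\ref{affine} gives for this product. The required
identities hold in every block, and they pass to the pairs in $g(\beta)$. For
$(a,b),(b,c)\in g(\tau)$ we get
\[
d\big((a,a),(a,b),(b,b)\big)=(b,a),\qquad d\big((a,b),(b,b),(b,c)\big)=(a,c).
\]
So the reflexive subalgebra $g(\tau)$ is symmetric and transitive.

(c) Tuples related by $g(\beta)$ lift to tuples $\bar u,\bar v$ related by $\beta$.
For such tuples $f(a,\bar u)$ and $f(a,\bar v)$ are $\beta$-related, so they are
equal exactly when their images under $g$ are. Hence the conditions defining the
two centralizers are equivalent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{difference}]
By Lemma~\ref{commutator}(b), a reflexive subalgebra of $\mu$ is a congruence, so
it is $0_A$ or $\mu$. Let $d$ be the term given by that lemma for $\mu$.

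Let $\pi_1,\pi_2\colon\mu\to A$ be the projections. On the algebra $\mu$ consider
the congruences $\beta=\ker\pi_1$ and
$\kappa=\pi_1^{-1}(\zeta)=\pi_2^{-1}(\zeta)$. We have $\ker\pi_2\cap\beta=0$ and
$\pi_2(\beta)=\mu$, so $(0:\beta)=\kappa$ by Lemma~\ref{commutator}(c). As
$\beta\subseteq\kappa$, the congruence $\beta$ is abelian.

Let $\Delta_0$ be the congruence of $\mu$ generated by the pairs
$((a,a),(a',a'))$ with $(a,a')\in\zeta$. For a congruence
$\sigma\supseteq\Delta_0$, put
\[
\tau_\sigma=\{(a,b)\in\mu\mid (a,a)\mathrel\sigma(a,b)\}.
\]
This is a reflexive subalgebra of $\mu$, so there are two cases.
\begin{itemize}
\item If $\tau_\sigma=\mu$, then $\sigma\supseteq\kappa$. Indeed,
$(a,b)\mathrel\sigma(a,a)\mathrel\sigma(a',a')\mathrel\sigma(a',b')$ whenever
$(a,b)\mathrel\kappa(a',b')$.
\item If $\tau_\sigma=0_A$, then $\sigma\cap\beta=0$. Indeed, if
$(a,b)\mathrel\sigma(a,b')$, then the polynomial $z\mapsto d(z,(a,b),(b,b))$ gives
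$(b,b)\mathrel\sigma(b,b')$, so $b=b'$. By Lemma~\ref{commutator}(a) it follows
that $\sigma\subseteq\kappa$, and the inclusion is strict since
$0\ne\beta\subseteq\kappa$.
\end{itemize}
A unary polynomial of the algebra $\mu$ sends $(a,a)$ to
$(f(a,\bar u),f(a,\bar v))$, where $\bar u$ and $\bar v$ are $\mu$-related. By the
definition of $\zeta$, it therefore sends a generating pair of $\Delta_0$ either to
two elements of $0_A$ or to two elements outside $0_A$. So $0_A$ is a union of
$\Delta_0$-blocks, and $\tau_{\Delta_0}=0_A$.

Choose a maximal congruence $\Delta\supseteq\Delta_0$ with $\tau_\Delta=0_A$, and
let $\delta\colon\mu\to D=\mu/\Delta$ be the quotient map. By the two cases above,
$\Delta\subsetneq\kappa$ and every strictly larger congruence contains $\kappa$.
So $D$ is subdirectly irreducible with monolith $\nu=\kappa/\Delta$, which
gives~(a).

By Lemma~\ref{commutator}(b), $\delta(\beta)$ is a congruence. It is nonzero and
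contained in $\nu$, so it equals $\nu$. By Lemma~\ref{commutator}(c), the preimage
of $(0:\nu)$ is $(0:\beta)=\kappa$. Thus $(0:\nu)=\nu$.

Finally, if $\delta(a,a)=\delta(a',b')$, then $(a,a')\in\zeta$ by (a). Hence
$(a',a')\mathrel\Delta(a',b')$, and so $a'=b'$. The converse in (b) holds because
$\Delta_0\subseteq\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{key}}

\begin{lem}\label{squaring}
Let $R\le_{sd}B\times P$, let $L$ be stable in $B$, and let $S\le_{sd}Q\times L$.
Suppose $S\circ\Link(R)\circ S^{-1}\ne0_Q$. Then every stable element of $P$ that
lies in $L\circ R$ is full for $S\circ R$.
\end{lem}

\begin{proof}
For any $R'\le_{sd}B\times P'$, the set $L\circ R'$ is stable in $P'$, and
$S\circ R'$ is subdirect in $Q\times(L\circ R')$. So Lemmas~\ref{closure}(i)
and~\ref{full} give the following.
\begin{quote}
$(\ast)$\quad If $S\circ R'$ has a fork, then every stable subuniverse of $P'$ that
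meets $L\circ R'$ contains an element that is full for $S\circ R'$.
\end{quote}
Let $\tau\le B^2$ be reflexive and symmetric, and suppose that
$S\circ\tau\circ\tau\circ S^{-1}\ne0_Q$. Then $S\circ\tau$ has a fork. By $(\ast)$
with $R'=\tau$, the set $L$ contains an element that is full for $S\circ\tau$.
Hence $S\circ\tau\circ S^{-1}\ne0_Q$.

The congruence $\Link(R)$ is obtained from $R\circ R^{-1}$ by repeated squaring.
Applying the previous paragraph repeatedly, we get
$S\circ R\circ R^{-1}\circ S^{-1}\ne0_Q$. So $S\circ R$ has a fork, and $(\ast)$
with $R'=R$ finishes the proof.
\end{proof}

Given $R\le_{sd}B^J$ and $x\in J$, we can view $R$ as a binary relation between
the coordinate $x$ and $\proj_{J\setminus\{x\}}(R)$. Let $\lambda_x$ denote
$\Link$ of this binary relation. It is a congruence of $B$.

\begin{lem}\label{notlinked}
Let $R\le_{sd}B^J$ and $a\in B^J\setminus R$ satisfy conditions 1 and 2 of
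Theorem~\ref{key}. If $r\in R$ agrees with $a$ outside a coordinate $x$, then
$(a_x,r_x)\notin\lambda_x$.
\end{lem}

\begin{proof}
Assume that $(a_x,r_x)\in\lambda_x$. For every $y\in J$, fix a strictly decreasing
chain of steps from $B$ to $\{a_y\}$. The tuple $p=\proj_{J\setminus\{x\}}(a)$ lies
in $P=\proj_{J\setminus\{x\}}(R)$, and it is stable in $P$ by
Lemma~\ref{closure}(r). In the binary relation $R\le_{sd}B\times P$, it has the
neighbour $r_x$ but not the neighbour $a_x$. So the chain for $x$ has consecutive
members $L_x\supsetneq C_x$ such that $p$ has a neighbour $b\in L_x$ and no
neighbour in $C_x$.

Case 1. The step $C_x$ has type $\TN$, say $C_x=\{q\}\circ S$ with
$S\le_{sd}Q\times L_x$. We have $(q,a_x)\in S$. As $b\notin C_x$, we also have
$(q',b)\in S$ for some $q'\ne q$. Moreover $(a_x,b)\in\lambda_x$, since $b$ and
$r_x$ are both neighbours of $p$. By Lemma~\ref{squaring}, $p$ is full for
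$S\circ R$. So $p$ has a neighbour in $C_x$, a contradiction.

Case 2. The step $C_x$ has type $\TA$. Start with $C_y=\{a_y\}$ for $y\ne x$, so
that $R\cap\prod_{y\in J}C_y=\varnothing$. Move the sets $C_y$ with $y\ne x$ up
their chains for as long as this intersection stays empty. Let
$K=\{y\in J\mid C_y\ne B\}$. Then $x\in K$, and $|K|>k(B)$ by condition 2.

For $y\in K$ let $L_y$ be the member of the chain just above $C_y$. By
construction, for each $y\in K$ there is $s^y\in R$ with $s^y_y\in L_y$ and
$s^y_z\in C_z$ for all $z\ne y$. We show that $C_y$ absorbs $L_y$ for every
$y\in K\setminus\{x\}$. Put
\[
M=\{s\in R\mid s_x\in L_x,\ s_y\in L_y,\ s_z\in C_z\text{ for all }z\ne x,y\}.
\]
The sets $\{s\in M\mid s_x\in C_x\}$ and $\{s\in M\mid s_y\in C_y\}$ are disjoint,
and they contain $s^y$ and $s^x$ respectively. The first absorbs $M$. By
Lemma~\ref{closure}, $M$ is stable in $\{s\in R\mid s_y\in L_y\}$. So, by
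Lemmas~\ref{closure}(h) and~\ref{restrict}, the second set is a step in $M$ of the
same type as $C_y$ in $L_y$. By Lemma~\ref{meets}, this type is not $\TN$.

Thus $C_y$ absorbs $L_y$ for all $y\in K$, and the fixed term of arity $k(B)$
witnesses all these absorptions. Apply it to tuples $s^y$ for $k(B)$ distinct
indices $y\in K$. In each coordinate $z\in K$, all arguments lie in $L_z$ and at
most one lies outside $C_z$. So the result is in $R\cap\prod_{y\in J}C_y$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Choose a minimal $J'\subseteq J$ with $\proj_{J'}(a)\notin\proj_{J'}(R)$. Then
$|J'|\ge3$ by condition 2. Replace $J$ by $J'$, replace $a$ by its projection, and
replace $R$ by a maximal subalgebra of $B^{J'}$ that contains $\proj_{J'}(R)$ and
omits this projection. Conditions 1--3 still hold, and it suffices to prove the
conclusion for the new relation with $J'=J$. By the minimality of $J'$, for every
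$y\in J$ some $r^y\in R$ differs from $a$ only at $y$.

For $y\in J$, consider all tuples obtained from tuples of $R$ by moving the
coordinate $y$ inside its $\lambda_y$-block. They form a subalgebra containing $R$,
and this subalgebra omits $a$ by Lemma~\ref{notlinked}. By maximality it equals
$R$. So $R$ is closed under all such moves. If every $\lambda_y$ were nonzero, then
every $\lambda_y$ would contain $\nu$, and condition 3 would give $a\in R$. Hence
$\lambda_x=0$ for some $x\in J$.

Fix $y\ne x$ and a third coordinate $z$. Let $\bar R$ be the image of $R$ when the
coordinate $y$ is factored by $\lambda_y$, and let $\bar r$ denote the image of
$r\in R$. Let $\eta_x$, $\eta_y$ and $\rho$ be the kernels of the projections of
$\bar R$ to $x$, to $y$ and to $J\setminus\{x,y\}$.

We have $\eta_x\cap\rho=0$ by the definition of $\lambda_y$. We also have
$\eta_y\cap\rho=0$, because $R$ is closed under moves at $y$ and $\lambda_x=0$. Put
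\[
\alpha=\eta_x\vee\eta_y,\qquad\beta=\alpha\cap\rho.
\]
By Lemma~\ref{commutator}(a),
$\beta\subseteq\alpha\subseteq(0:\rho)\subseteq(0:\beta)$. In particular, $\beta$
is abelian.

The tuples $\bar r^x$ and $\bar r^y$ are $\rho$-related, and
$\bar r^x\mathrel{\eta_y}\bar r^z\mathrel{\eta_x}\bar r^y$. So they are
$\beta$-related. They differ at $x$, and by Lemma~\ref{notlinked} they also differ
at $y$.

Let $g\colon\bar R\to B$ be the projection to $x$. By Lemma~\ref{commutator}(b),
$g(\beta)$ is a congruence. It is nonzero, so it contains $\nu$. Now
Lemma~\ref{commutator}(c) gives
\[
\nu\subseteq g(\beta)\subseteq g(\alpha)\subseteq(0:g(\beta))\subseteq(0:\nu).
\]
Thus $\nu$ is abelian, which also gives the required implication for $y=x$.

Finally, $\alpha\supsetneq\eta_y$. So there is a nonzero congruence $\theta$ of $B$
such that, for $r,r'\in R$, we have $(\bar r,\bar r')\in\alpha$ exactly when
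$(r_y,r'_y)\in\theta$. Since $\nu\subseteq\theta$, the condition
$(r_y,r'_y)\in\nu$ implies $(r_x,r'_x)\in g(\alpha)\subseteq(0:\nu)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} L. Barto and M. Kozik. Absorbing subalgebras, cyclic terms, and the
constraint satisfaction problem. \emph{Log. Methods Comput. Sci.} 8(1:7), 2012.

\bibitem{BKS} L. Barto, M. Kozik and D. Stanovsk\'y. Mal'tsev conditions, lack of
absorption, and solvability. \emph{Algebra Universalis} 74:185--206, 2015.

\bibitem{Brady} Z. Brady. Notes on CSPs and polymorphisms. arXiv:2210.07383.

\bibitem{Bul17} A. Bulatov. A dichotomy theorem for nonuniform CSPs.
\emph{FOCS 2017}, 319--330. Full version: arXiv:1703.03021.

\bibitem{Bul20} A. Bulatov. A dichotomy theorem for nonuniform CSPs simplified.
arXiv:2007.09099.

\bibitem{BD} A. Bulatov and V. Dalmau. A simple algorithm for Mal'tsev constraints.
\emph{SIAM J. Comput.} 36(1):16--27, 2006.

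\bibitem{BJK} A. Bulatov, P. Jeavons and A. Krokhin. Classifying the complexity of
constraints using finite algebras. \emph{SIAM J. Comput.} 34(3):720--742, 2005.

\bibitem{FV} T. Feder and M. Vardi. The computational structure of monotone monadic
SNP and constraint satisfaction: a study through Datalog and group theory.
\emph{SIAM J. Comput.} 28(1):57--104, 1998.

\bibitem{Freese} R. Freese. Subdirectly irreducible algebras in modular varieties.
In \emph{Universal Algebra and Lattice Theory (Puebla, 1982)}, Lecture Notes in
Math. 1004. Springer, 1983.

\bibitem{HM} D. Hobby and R. McKenzie. \emph{The Structure of Finite Algebras}.
Contemp. Math. 76. AMS, 1988.

\bibitem{KS} K. Kearnes and \'A. Szendrei. Clones of algebras with parallelogram
terms. \emph{Internat. J. Algebra Comput.} 22(1), 2012.

\bibitem{SMB} P. Markovi\'c, M. Mar\'oti, R. McKenzie and A. Proki\'c. SMB algebras
II: On the constraint satisfaction problem over semilattices of Mal'cev blocks.
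arXiv:2604.05161.

\bibitem{MM} M. Mar\'oti and R. McKenzie. Existence theorems for weakly symmetric
operations. \emph{Algebra Universalis} 59:463--489, 2008.

\bibitem{Willard} R. Willard. Abelian congruences and similarity in varieties with
a weak difference term. arXiv:2502.20517.

\bibitem{Zhuk20} D. Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}
67(5), Article 30, 2020. Conference version: \emph{FOCS 2017}, 331--342.

\bibitem{Zhuk24} D. Zhuk. A simplified proof of the CSP Dichotomy Conjecture and
XY-symmetric operations. arXiv:2404.01080.

\end{thebibliography}
\end{document}
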